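\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,parskip,amsmath,amssymb,mathtools,enumitem,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}{\bar{\jmath}}
\newcommand{\qed}{\hfill$\square$}

\begin{document}
\title{Quantile Regression with Many Predetermined Regressors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast the number $p$ of regressors may grow with the sample size $n$ in a quantile regression whose regressors react to past outcomes. Up to logarithms, linear contrasts of the unsmoothed estimator are asymptotically normal if $p^3d=o(n^2)$. Here $d$ measures how many of the last observations are needed for the second moments of the regressors to stabilize. No stationarity or mixing is required. We show that the exponents in this condition cannot be improved. In particular, if the second moments converge at the same rate as in random samples, the critical dimension is $n^{3/7}$. Above it, the usual $t$-test can reject a true hypothesis with probability approaching one, although the errors are IID normal and least squares remains valid. Finally, for stationary autoregressions our result extends the admissible lag order from $n^{1/3}$ to $n^{1/2}$, up to logarithms.
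\end{abstract}

\section{Introduction}

The regression quantiles of Koenker and Bassett (1978) are a standard tool for the analysis of time series. They are used to fit quantile autoregressions (Koenker and Xiao, 2006) and distributed lag models (Galvao et al., 2013), and to test for Granger causality in quantiles (Chuang et al., 2009). In all these applications the regressors are only predetermined: they are known one period ahead, but they depend on earlier errors. With several lags of several series, their number $p$ quickly becomes large. One would therefore like to know how large $p$ may be, relative to the sample size $n$, before the usual normal approximation breaks down.

For independent observations, this question goes back to Welsh (1989) and He and Shao (2000), who obtain asymptotic normality if $p^3/n\to0$, up to logarithms. Chao et al.\ (2017) and Belloni et al.\ (2019) treat the quantile regression process. He et al.\ (2023) record the cubic condition as the best one known for the standard estimator, and weaken it to $p^{8/3}/n\to0$ by smoothing the objective function. For time series, Zernov et al.\ (2009) allow for a growing truncation lag. More recently, Luo and Zhou (2026) have derived a Bahadur representation for sieve estimators with a remainder of order $(p/n)^{3/4}\log^3n$. Such a remainder is negligible at the root-$n$ scale only under the cubic condition.

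These results leave open whether the cubic condition is a property of the estimator or of the proofs. They also leave open whether feedback from errors to regressors changes the answer. For fixed $p$, feedback is usually harmless once the second moments of the regressors stabilize; see Lai and Wei (1982) for least squares and Qu (2008) for regression quantiles. When $p$ grows, however, Mikusheva and S\o lvsten (2023) show that it can seriously bias least squares.

In this paper, we answer both questions for well-spread designs, allowing feedback of unrestricted form. The relevant quantity turns out to be the length $d\in[p,n]$ from which on windows at the \emph{end} of the sample have stable second moments. We show that a root-$n$ scaled contrast has a Bahadur remainder of order
\[
(p/n)^{1/4}+(p^3d/n^2)^{1/4},
\]
up to logarithms. We also construct designs in which the second term is attained. The critical dimension thus moves from $n^{1/2}$ to $n^{1/3}$ as $d$ moves from $p$ to $n$. Under the customary law of large numbers for partial sums of second moments, with the rate known from random samples, it equals $n^{3/7}$.

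The proof rests on two ideas. {\it First}, the signs of the errors are IID whatever the feedback. We use this to turn the subgradient over a block of dates into an exactly Gaussian vector by a small perturbation. Given the past and the sign of an error, this vector carries no information about the size of that error. The non-smooth remainder can therefore be evaluated at this vector as if it were a constant. {\it Second}, we approximate the estimator by a sequence of Newton steps, each of which uses half of the observations that are still left. The first idea is applied once at each step.

The independence of the signs is the basis of exact sign-based inference; see Coudin and Dufour (2009). Our perturbation combines the Skorokhod embedding with the device of filling up the conditional variance of a martingale to a fixed value, as in Bolthausen (1982). A related Gaussian coupling is used by Eldan et al.\ (2020). What we add is the conditional independence just described, its use over successive blocks, and the matching lower bound.

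Section 2 introduces the model. Section 3 contains the growth condition, the resulting tests, and the designs which show that the condition is needed. Section 4 applies the results to autoregressions with many lags, and Section 5 concludes. All proofs are in the Appendix.

We write $\Vert\cdot\Vert$ for the Euclidean and spectral norms, $\Vert\cdot\Vert_F$ for the Frobenius norm, and $\Phi$ and $\phi$ for the standard normal distribution and density functions. Set $\ell\coloneqq\log n$. The relation $a\la b$, or $b\ga a$, means that $a\le\ell^Cb$ for large $n$, where $C$ depends only on the fixed constants in the assumptions. A term whose norm is $\la b$ is denoted by $\tO(b)$. ``With probability approaching one'' is abbreviated to w.p.a.1.

\section{Predetermined Regressors}

Fix $\tau\in(0,1)$. For each $n$, let $(\F_t)_{0\le t\le n}$ be a filtration such that the scalar $y_t$ is $\F_t$-measurable and the $p\times1$ vector $x_t$ is $\F_{t-1}$-measurable. We consider the model
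\begin{equation}\label{model}
y_t=x_t'\beta+u_t,\qquad \mathsf P(u_t\le0\mid\F_{t-1})=\tau,\qquad t=1,\dots,n.
\end{equation}
Everything except $\tau$ may depend on $n$. We do not model the way in which $x_t$ depends on the past. It may consist of lags, or be chosen by a policy maker or an experimenter who has seen all earlier outcomes.

The estimator is any
\[
\hat\beta\in\operatorname*{arg\,min}_{b\in\mathbb R^p}\sum_{t=1}^n\rho_\tau(y_t-x_t'b),\qquad \rho_\tau(u)\coloneqq u(\tau-1\{u\le0\}).
\]
We are interested in $a'\beta$ for a non-random unit vector $a$. In a test of Granger causality, for instance, $a$ selects the coefficient of the potential cause, while the other regressors are controls.

Let $\psi_t\coloneqq\tau-1\{u_t\le0\}$. This variable takes two values, whose conditional probabilities are fixed by \eqref{model}. It is hence independent of $\F_{t-1}$, with mean zero and variance $\sigma^2\coloneqq\tau(1-\tau)$.

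\section{Asymptotic Theory}

Let $p^2\le n$, and put $K\coloneqq\ell^\kappa$ for some fixed $\kappa\ge1$. We work with the following assumptions.

\begin{assumption}\label{A}
Given $\F_{t-1}$, the error $u_t$ has distribution function $F_t$ and density $f_t$, where $f_t(v)\le K$ and $|f_t(v)-f_t(0)|\le K|v|$ for all $v$.
\end{assumption}

\begin{assumption}\label{B}
There is a non-random symmetric matrix $H$ with eigenvalues in $[1/K,K]$ such that w.p.a.1:
\begin{enumerate}[label=\textnormal{\textbf{B.\arabic*}}]
\item $\min_t\Vert x_t\Vert^2\ge p/K$, and $\Vert\sum_{t\in A}x_tx_t'\Vert\le K(p+|A|)$ for all $A\subset\{1,\dots,n\}$.
\item $\Vert\sum_{t=1}^nf_t(0)x_tx_t'-nH\Vert\le K\sqrt{np}$.
\item $\max_t|z_t|\le K$, where $z_t\coloneqq a'H^{-1}x_t$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{C}
There are a number $d\in[p,n]$ and non-random symmetric matrices $J_t$ with eigenvalues in $[1/K,K]$ such that w.p.a.1
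\[
\bigg\Vert\sum_{t=n-m+1}^n(x_tx_t'-J_t)\bigg\Vert\le Km\,(d/m)^{1/4}\qquad\text{for all integers }m\in[d,n].
\]
\end{assumption}

Assumption \ref{A} permits conditional heteroskedasticity and requires no moments of the errors. Assumption \ref{B} lists properties of random samples from a well-conditioned sub-Gaussian design with an intercept. We impose them only on the realized regressors. Assumption B.1 says that no small set of dates dominates any direction, which rules out large sets of dummy variables. Assumption \ref{C} bounds a backward CUSUM of the second moments and allows for deterministic breaks in these moments. It holds, after enlarging $\kappa$, whenever its left-hand side is $\la\sqrt{pm}+d$. For $d=n$ it already follows from B.1.

\subsection{A Sufficient Growth Condition}

Our main result is the following Bahadur representation.

\begin{proposition}\label{main}
Under Assumptions \ref{A}, \ref{B}, and \ref{C}, w.p.a.1,
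\[
\bigg|\sqrt n\,a'(\hat\beta-\beta)-\frac1{\sqrt n}\sum_{t=1}^nz_t\psi_t\bigg|\la\Big(\frac pn\Big)^{1/4}+\Big(\frac{p^3d}{n^2}\Big)^{1/4}.
\]
\end{proposition}

For fixed $p$, the first term is the rate of Kiefer (1967), up to logarithms. The second term reduces to the familiar bound $(p^3/n)^{1/4}$ if $d=n$, and to $p/\sqrt n$ if $d=p$.

\begin{corollary}\label{clt}
Let Assumptions \ref{A}--\ref{C} hold. There is a constant $C=C(\kappa,\tau)$ such that, if
\begin{equation}\label{growth}
\ell^C\Big(\frac{p^3d}{n^2}+\frac dn\Big)\to0,
\end{equation}
then $\sqrt n\,a'(\hat\beta-\beta)/\sqrt{a'Va}\to_d\mathcal N(0,1)$, where $V\coloneqq\sigma^2H^{-1}\big(n^{-1}\sum_{t=1}^nJ_t\big)H^{-1}$.
\end{corollary}

The term $d/n$ in \eqref{growth} serves only to stabilize the variance of the linear term. Table \ref{tab} shows what the condition means in three cases.

\begin{table}[ht]
\centering
\begin{tabular}{lcc}
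\toprule
bound on the left-hand side in Assumption \ref{C} & $d$ & admissible $p$\\
\midrule
$\sqrt{pm}$, as in stationary autoregressions & $p$ & $n^{1/2}$\\
$\sqrt{np}$, the full-sample rate for IID data & $\sqrt{np}$ & $n^{3/7}$\\
$\sqrt{pm}+n^\gamma$, with $1/2<\gamma<1$ & $n^\gamma$ & $n^{(2-\gamma)/3}$\\
\bottomrule
\end{tabular}
\caption{Largest dimension permitted by \eqref{growth}, up to logarithms.}\label{tab}
\end{table}

\subsection{Practical Implementation}

The usual standard errors need no modification, and $d$ need not be known. Following Powell (1991), take $b_n\coloneqq n^{-c}$ for some $c\in(0,1/2)$ and set
\[
\hat H\coloneqq\frac1{2nb_n}\sum_{t=1}^n1\{|y_t-x_t'\hat\beta|\le b_n\}x_tx_t',\qquad
\hat V\coloneqq\sigma^2\hat H^{-1}\Big(\frac1n\sum_{t=1}^nx_tx_t'\Big)\hat H^{-1}.
\]

\begin{corollary}\label{wald}
Let $D$ be a non-random $p\times p_0$ matrix with orthonormal columns, where $p_0$ is fixed. If the conditions of Corollary \ref{clt} hold for each column of $D$, with $C$ large enough, then
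\[
{\sf Wald}\coloneqq n(\hat\beta-\beta)'D(D'\hat VD)^{-1}D'(\hat\beta-\beta)\to_d\chi^2(p_0).
\]
\end{corollary}

For $D=a$, we refer to this test as the $t$-test.

\subsection{Necessity of the Growth Condition}

We now show that the second term in Proposition \ref{main} is attained. Let $\tau=1/2$, $\beta=0$, and
\begin{equation}\label{range}
p=\lfloor n^\alpha\rfloor,\qquad d=2\lfloor n^\gamma/2\rfloor,\qquad 1/3<\alpha<1/2,\qquad 2-3\alpha<\gamma<1.
\end{equation}
The lower bound on $\gamma$ says that $p^3d/n^2$ diverges at a polynomial rate. Partition $x_t=(x_{1t},w_t')'$, where $w_t$ contains $k\coloneqq p-1$ controls. Put
\[
f\coloneqq\phi(0),\qquad h\coloneqq\frac{\sqrt{kd}}{2fn},\qquad\omega\coloneqq p^{3/4}d^{1/4}.
\]
The data are generated from uniform random signs $s_t$, errors $e_t\sim\mathcal N(0,1)$, and vectors $\xi_t$, all independent. The vector $\xi_t$ is uniform on $\{-1,1\}^k$ for $t\le n-d$ and $\mathcal N(0,I_k)$ afterwards.

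{\bf Algorithm 1.}
\begin{enumerate}[leftmargin=48pt]
\item[\it Step 1] For $t\le n-d$, set $x_{1t}=s_t$, $w_t=\xi_t$, and $y_t=e_t$.
\item[\it Step 2] On these observations, run the median regression of $y_t$ on $w_t$ alone, with coefficient $\tilde b$. Compute $v_t\coloneqq(w_t'\tilde b-y_t)/h$, $g_t\coloneqq v_t\phi(v_t)$, and
\[
Q\coloneqq\sum_{t\le n-d}s_tg_tw_tw_t',\qquad S\coloneqq Q/\max\{\Vert Q\Vert,\omega\}.
\]
\item[\it Step 3] For $t>n-d$, proceed as follows. If $\gamma\le(1+\alpha)/2$, set
\[
x_{1t}=s_t,\qquad w_t=(I_k+S/4)^{1/2}\xi_t,\qquad y_t=e_t.
\]
Otherwise, let $\lambda_t\coloneqq(1+(-1)^t/2)^{1/2}$ and set
\[
x_{1t}=\lambda_ts_t,\qquad w_t=\lambda_t\big(I_k+(-1)^tS/2\big)^{1/2}\xi_t,\qquad y_t=\lambda_t^2e_t.
\]
\end{enumerate}

Thus, feedback occurs only once, and it affects only the covariance matrix of the last $d$ controls. In the second version of Step 3, the factors $\lambda_t$ keep the density-weighted matrix in B.2 unchanged on average.

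\begin{proposition}\label{lower}
Let \eqref{range} hold, and let $a$ be the first coordinate vector. The data from Algorithm 1 satisfy Assumptions \ref{A}--\ref{C} with $H=fI_p$ and $J_t=I_p$. Moreover, w.p.a.1,
\[
\sqrt n\,a'(\hat\beta-\beta)\ga\Big(\frac{p^3d}{n^2}\Big)^{1/4},
\]
and the $t$-test rejects the true hypothesis $a'\beta=0$ at any fixed level.
\end{proposition}

The mechanism is as follows. The last $d$ observations move the fitted hyperplane by about $h$, so that some earlier residuals change sign. This movement has mean zero, but its covariance matrix can be chosen. Step 2 chooses it so that the sign changes which raise the first coefficient become slightly more likely than those which lower it. Least squares, whose score is linear, is not exposed to this effect.

Both propositions can be combined under a condition of the kind used in the literature on structural breaks (e.g.\ Qu, 2008). Suppose that, for a non-random $J$ with eigenvalues in $[1/K,K]$, w.p.a.1,
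\begin{equation}\label{lln}
\sup_{\lambda\in[0,1]}\bigg\Vert\frac1n\sum_{t\le\lambda n}x_tx_t'-\lambda J\bigg\Vert\la\sqrt{p/n}.
\end{equation}

\begin{corollary}\label{threeseven}
Let $p=\lfloor n^\alpha\rfloor$.
\begin{enumerate}
\item[\textnormal{($i$)}] If $\alpha<3/7$, the $t$-test has correct asymptotic size under Assumptions \ref{A}, \ref{B}, and \eqref{lln}.
\item[\textnormal{($ii$)}] If $3/7<\alpha<1/2$, there is a median regression with IID standard normal errors that satisfies these conditions and in which the $t$-test rejects a true hypothesis w.p.a.1. In the same model, the least squares estimator obeys $\sqrt n\,a'(\hat\beta_{\rm LS}-\beta)\to_d\mathcal N(0,1)$.
\end{enumerate}
\end{corollary}

Taking $\gamma$ close to one in Proposition \ref{lower} produces a failure for every $\alpha>1/3$, although the second moments still converge at a polynomial rate. Hence, the cubic exponent cannot be improved if nothing is assumed about the speed of this convergence.

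\section{Illustration: Autoregressions with Many Lags}

In a stationary model, the end of the sample looks like any other part of it, which suggests $d=p$. To confirm this, let $y_t$ be the first component of a strictly stationary, causal, square integrable process of fixed dimension,
\[
Y_t=g(Y_{t-1},\dots,Y_{t-q},\eps_t),
\]
where the $\eps_t$ are IID standard normal vectors. Let $\F_t\coloneqq\sigma(\eps_s:s\le t)$ and $x_t\coloneqq(1,Y_{t-1}',\dots,Y_{t-q}')'$. The map $g$ and the lag order $q$ may depend on $n$.

\begin{assumption}\label{D}
There are constants $\rho<1$ and $L<\infty$ such that:
\begin{enumerate}[label=\textnormal{\textbf{D.\arabic*}}]
\item On a state space that is invariant under the recursion,
\[
\Vert g(\mathsf y_1,\dots,\mathsf y_q,e)-g(\tilde{\mathsf y}_1,\dots,\tilde{\mathsf y}_q,\tilde e)\Vert\le\sum_{i=1}^q\rho_i\Vert\mathsf y_i-\tilde{\mathsf y}_i\Vert+L\Vert e-\tilde e\Vert,
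\]
where $\rho_i\ge0$ and $\sum_i\rho_i\le\rho$.
\item The eigenvalues of the spectral density matrix of $Y_t$ are at least $1/L$.
\item Model \eqref{model} and Assumption \ref{A} hold with $f_t(0)=\varphi(x_t)$, where $1/L\le\varphi\le L$ and $\varphi$ has Lipschitz constant at most $n^L$.
\end{enumerate}
\end{assumption}

One example is a Gaussian vector autoregression with a fixed non-singular innovation covariance and coefficient matrices whose norms sum to at most $\rho$. Another is the quantile autoregression $y_t=\theta_0(U_t)+\sum_{i=1}^q\theta_i(U_t)y_{t-i}$, with $U_t=\Phi(\eps_t)$, on a bounded invariant interval. There, it suffices that $\sum_{i\ge1}\sup|\theta_i|\le\rho$, that $\sum_{i\ge0}\sup(|\theta_i'|+|\theta_i''|)$ is bounded, and that the derivative of the right-hand side in $U_t$ is bounded below by a positive constant.

\begin{proposition}\label{ar}
Let Assumption \ref{D} hold, let $p^2\le n$, and centre the lags at their mean. Then Assumptions \ref{B} and \ref{C} hold with $d=p$ for some $\kappa$ and any sequence of unit vectors $a$. Consequently, the remainder in Proposition \ref{main} is $\la(p/n)^{1/4}+p/\sqrt n$. For a sufficiently large constant $C$, Wald tests of a fixed number of restrictions on the slope coefficients have correct asymptotic size if $p^2\ell^C/n\to0$.
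\end{proposition}

Centring changes neither the slope estimates nor the Wald statistic, so the mean need not be known. The proposition covers, in particular, tests of Granger causality at a given quantile in which a fixed number of lags is tested and a growing number is controlled for.

\section{Conclusion}

With predetermined regressors, the normal approximation for regression quantiles is governed by $p^3d/n^2$. The cubic condition is far too strong for stationary autoregressions, yet its exponent is the right one when only convergence of the second moments is known. Our lower bound concerns the worst case over designs and is sharp in the exponents; we have not tried to find the best powers of the logarithm. Natural next steps are uniformity over a range of quantile levels and designs with many dummy variables, which Assumption B.1 excludes.

\section*{References}
\begingroup\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=2pt}
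\item Belloni, A., V. Chernozhukov, D. Chetverikov, and I. Fern\'andez-Val (2019). Conditional quantile processes based on series or many regressors. {\it Journal of Econometrics} 213, 4--29.
\item Bolthausen, E. (1982). Exact convergence rates in some martingale central limit theorems. {\it Annals of Probability} 10, 672--688.
\item Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space. {\it Inventiones Mathematicae} 30, 207--216.
\item Chao, S.-K., S. Volgushev, and G. Cheng (2017). Quantile processes for semi and nonparametric regression. {\it Electronic Journal of Statistics} 11, 3272--3331.
\item Chuang, C.-C., C.-M. Kuan, and H.-Y. Lin (2009). Causality in quantiles and dynamic stock return--volume relations. {\it Journal of Banking \& Finance} 33, 1351--1360.
\item Coudin, E. and J.-M. Dufour (2009). Finite-sample distribution-free inference in linear median regressions under heteroscedasticity and non-linear dependence of unknown form. {\it Econometrics Journal} 12, S19--S49.
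\item Eldan, R., D. Mikulincer, and A. Zhai (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. {\it Annals of Probability} 48, 2494--2524.
\item Freedman, D. A. (1975). On tail probabilities for martingales. {\it Annals of Probability} 3, 100--118.
\item Galvao, A. F., G. Montes-Rojas, and S. Y. Park (2013). Quantile autoregressive distributed lag model with an application to house price returns. {\it Oxford Bulletin of Economics and Statistics} 75, 307--321.
\item Hall, P. and C. C. Heyde (1980). {\it Martingale Limit Theory and Its Application}. Academic Press.
\item He, X., X. Pan, K. M. Tan, and W.-X. Zhou (2023). Smoothed quantile regression with large-scale inference. {\it Journal of Econometrics} 232, 367--388.
\item He, X. and Q.-M. Shao (2000). On parameters of increasing dimensions. {\it Journal of Multivariate Analysis} 73, 120--135.
\item Kiefer, J. (1967). On Bahadur's representation of sample quantiles. {\it Annals of Mathematical Statistics} 38, 1323--1342.
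\item Koenker, R. and G. Bassett (1978). Regression quantiles. {\it Econometrica} 46, 33--50.
\item Koenker, R. and Z. Xiao (2006). Quantile autoregression. {\it Journal of the American Statistical Association} 101, 980--990.
\item Krahmer, F., S. Mendelson, and H. Rauhut (2014). Suprema of chaos processes and the restricted isometry property. {\it Communications on Pure and Applied Mathematics} 67, 1877--1904.
\item Lai, T. L. and C. Z. Wei (1982). Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems. {\it Annals of Statistics} 10, 154--166.
\item Luo, T. and Z. Zhou (2026). Simultaneous inference for nonlinear time series, a sieve M-regression approach. arXiv:2605.02253.
\item Mikusheva, A. and M. S\o lvsten (2023). Linear regression with weak exogeneity. arXiv:2308.08958.
\item Powell, J. L. (1991). Estimation of monotonic regression models under quantile restrictions. In {\it Nonparametric and Semiparametric Methods in Econometrics and Statistics}. Cambridge University Press.
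\item Qu, Z. (2008). Testing for structural change in regression quantiles. {\it Journal of Econometrics} 146, 170--184.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. {\it Foundations of Computational Mathematics} 12, 389--434.
\item Vershynin, R. (2018). {\it High-Dimensional Probability}. Cambridge University Press.
\item Welsh, A. H. (1989). On M-processes and M-estimation. {\it Annals of Statistics} 17, 337--361.
\item Zernov, S., V. Zinde-Walsh, and J. W. Galbraith (2009). Asymptotics for estimation of quantile regressions with truncated infinite-dimensional processes. {\it Journal of Multivariate Analysis} 100, 497--508.
\end{list}
\endgroup

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\section{Proofs}

Throughout, $n$ is large, $I$ denotes an interval of dates, and $\mathcal E$ is the event on which the inequalities in Assumptions \ref{B} and \ref{C} hold. We set $x_t=0$, keeping $u_t$, at every date at which $p/K\le\Vert x_t\Vert^2\le K(p+1)$ or $|z_t|\le K$ fails. This modification is predictable and changes nothing on $\mathcal E$. Dates with $x_t=0$ contribute nothing to the sums below.

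For a unit vector $v$, B.1 shows that the $i$th largest of the numbers $(x_t'v)^2$ is at most $K(1+p/i)$. In particular, fewer than $p$ of them exceed $2K$. Using $p^2\le n$ and H\"older's inequality, we obtain on $\mathcal E$, uniformly in $v$, $I$, and $A$,
\begin{equation}\label{mom}
\begin{gathered}
\sum_{t=1}^n|x_t'v|^r\la n\quad(1\le r\le4),\qquad\sum_{t\in I}|x_t'v|\la|I|+p,\\
\sum_{t\in A}\big(|x_t'v|+(x_t'v)^2\big)\la p\quad\text{if }|A|\la p.
\end{gathered}
\end{equation}

Let $\mathcal D\ni0$ be an $n^{-5}$-net of the ball of radius $3n$ in $\mathbb R^p$, with $|\mathcal D|\le n^{7p}$. For fixed $\delta$, the event $|u_t-x_t'\delta|\le n^{-3}$ has conditional probability at most $n^{-2}$. The probability that it occurs at $10p$ or more dates is therefore at most $n^{-10p}$. A union bound over $\mathcal D$ gives the following statement w.p.a.1:
\begin{equation}\label{ties}
\parbox{0.84\textwidth}{For every $\Vert\delta\Vert\le3n$, at most $10p$ residuals $u_t-x_t'\delta$ vanish, and rounding $\delta$ to $\mathcal D$ changes at most $10p$ of the indicators $1\{u_t\le x_t'\delta\}$.}
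\end{equation}
The same holds if a non-random constant is added to the thresholds $x_t'\delta$.

\begin{lemma}\label{free}
Let $\Theta$ be a non-random set with $|\Theta|\le n^{cr}$, where $c$ is fixed and $r\ge1$. For each $\theta\in\Theta$, let $\Delta_t(\theta)$ be martingale differences that are uniformly bounded by a fixed power of $\ell$. Let $V_I(\theta)$ be the sum of their conditional variances over $I$. With probability at least $1-n^{-3}$,
\[
\Big|\sum_{t\in I}\Delta_t(\theta)\Big|\la r+\sqrt{rV_I(\theta)}\qquad\text{for all }\theta\text{ and }I.
\]
\end{lemma}

\textbf{Proof of Lemma \ref{free}.} Let $|\Delta_t|\le b$. The inequality of Freedman (1975) gives
\[
\mathsf P\Big(\Big|\sum_{t\in I}\Delta_t\Big|\ge y,\ V_I\le v\Big)\le2\exp\{-y^2/(2v+2by)\}.
\]
Take $v=2^ib^2$ for $0\le i\le\lceil\log_2n\rceil$, and let $y$ be a large multiple of $br\ell+\sqrt{r\ell v}$. A union bound over $i$, $I$, and $\theta$ proves the claim. \qed

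Put $\hat\delta\coloneqq\hat\beta-\beta$. Let $F_t^*$ be the distribution function of $u_t$ given $\F_{t-1}$ and $\psi_t$. Its density is at most $K/\min(\tau,1-\tau)$. Define
\[
M_I(\delta)\coloneqq\sum_{t\in I}x_t\big(F_t(x_t'\delta)-1\{u_t\le x_t'\delta\}\big),\qquad
R_I(\delta)\coloneqq\sum_{t\in I}z_t\big(F_t^*(x_t'\delta)-1\{u_t\le x_t'\delta\}\big).
\]
The index $I$ is dropped for the full sample. Note that $M_I(0)=\sum_{t\in I}x_t\psi_t$.

\begin{lemma}\label{basic}
The following hold w.p.a.1, uniformly in $I$, $\Vert\delta\Vert\le1$, and $\tilde\delta\in\mathbb R^p$.
\begin{enumerate}
\item[\textnormal{($i$)}] $\Vert M_I(0)\Vert\la p+\sqrt{p|I|}$ and $\Vert M_I(\delta)-M_I(\tilde\delta)\Vert\la p+\big(p(|I|+p)\Vert\delta-\tilde\delta\Vert\big)^{1/2}$.
\item[\textnormal{($ii$)}] $|R(\delta)-R(\tilde\delta)|\la p+\big(np\Vert\delta-\tilde\delta\Vert\big)^{1/2}$.
\item[\textnormal{($iii$)}] $\Vert\hat\delta\Vert\la\sqrt{p/n}$ and $nH\hat\delta=M(\hat\delta)+\tO(p)$.
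\item[\textnormal{($iv$)}] $na'\hat\delta=\sum_{t=1}^nz_t\psi_t+R(\hat\delta)+\tO(p)$.
\end{enumerate}
\end{lemma}

\textbf{Proof of Lemma \ref{basic}.} ($i$) It suffices to bound the inner product with every $v$ in a $1/2$-net of the unit sphere. By \eqref{mom}, the dates with $(x_t'v)^2>2K$ contribute $\tO(p)$. Deleting them is a predictable operation and leaves martingale differences bounded by $2\sqrt{2K}$. For $M_I(0)$, their conditional variances sum to $\tO(|I|)$. For the increment, they sum to at most
\[
2K^2\sum_{t\in I}|x_t'(\delta-\tilde\delta)|\la(|I|+p)\Vert\delta-\tilde\delta\Vert.
\]
Lemma \ref{free} with $r=p$ proves the claim for $\delta,\tilde\delta\in\mathcal D$. Rounding to $\mathcal D$ costs $\tO(p)$, by \eqref{mom}, \eqref{ties}, and the Lipschitz continuity of $F_t$. For $\Vert\tilde\delta\Vert>3n$, the claim follows from the trivial bound $\Vert M_I\Vert\la|I|+p$.

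($ii$) The same argument applies with the bounded weights $z_t$ in place of $x_t'v$.

($iii$) Let $G(\delta)\coloneqq\sum_tx_t(\tau-1\{u_t\le x_t'\delta\})$, so that $-G(\delta)$ is a subgradient of the objective function at $\beta+\delta$. Assumptions \ref{A} and B.2, together with \eqref{mom}, give
\begin{equation}\label{G}
G(\delta)=M(\delta)-nH\delta+\tO\big(\sqrt{np}\,\Vert\delta\Vert+n\Vert\delta\Vert^2\big).
\end{equation}
By ($i$), $\Vert M(\delta)\Vert\la\sqrt{np}$ on the unit ball. Hence $\delta'G(\delta)<0$ on the sphere of radius $\ell^C\sqrt{p/n}$ if $C$ is large. By convexity, $\hat\delta$ lies in the ball of this radius. The optimality condition states that $G(\hat\delta)$ is a linear combination, with coefficients in $[-1,1]$, of those $x_t$ whose residuals vanish. Thus $G(\hat\delta)=\tO(p)$ by \eqref{mom} and \eqref{ties}, and the claim follows from \eqref{G}.

($iv$) Let $\nu_t(v)\coloneqq F_t(v)/\tau$ for $v\le0$, and $\nu_t(v)\coloneqq(1-F_t(v))/(1-\tau)$ for $v>0$. Checking the two values of $\psi_t$ shows that $F_t(v)-F_t^*(v)=\psi_t\nu_t(v)$. Therefore,
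\[
a'H^{-1}M(\delta)=\sum_tz_t\psi_t+R(\delta)+\sum_tz_t\psi_t\big(\nu_t(x_t'\delta)-1\big).
\]
Since $|\nu_t(v)-1|\la\min(1,|v|)$, the last sum is a martingale with conditional variance $\tO(n\Vert\delta\Vert^2)$. By Lemma \ref{free} and rounding, it is $\tO(p+\sqrt{np}\,\Vert\delta\Vert)$ uniformly on the unit ball. Now use ($iii$). \qed

It remains to bound $R(\hat\delta)$. Let $m_0\coloneqq n$ and $m_{j+1}\coloneqq\lceil m_j/2\rceil$, and let $\jb$ be the first index with $m_{\jb}\le2d$. Then $m_{\jb}\ge d$ and $\jb\le2\ell$. Set
\[
t_j\coloneqq n-m_j,\qquad I_j\coloneqq(t_j,t_{j+1}],\qquad\eta_j\coloneqq\frac{\sqrt{pm_j}}n,\qquad\omega_j\coloneqq\sqrt{np\eta_j}=p^{3/4}m_j^{1/4},
\]
so that $p\le\omega_j\le n\eta_j$. Let $\epsilon_j\coloneqq\ell^{C_0}(d/m_j)^{1/4}$, with a constant $C_0$ that is fixed in the proof of Lemma \ref{gauss}. For $j<\jb$, define the non-random matrices
\[
B_j\coloneqq\sigma^2\sum_{t\in I_j}J_t+\epsilon_jm_jI_p,\qquad\Gamma_j\coloneqq(nH)^{-1}B_j(nH)^{-1},\qquad\Omega_j\coloneqq\Omega_{j+1}+\Gamma_j,
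\]
starting from $\Omega_{\jb}\coloneqq dn^{-2}I_p$. Up to powers of $\ell$, all eigenvalues of $\Omega_j$ are of order $m_j/n^2$. Hence $h_{tj}\coloneqq(x_t'\Omega_jx_t)^{1/2}$ satisfies $\eta_j\la h_{tj}\la\eta_j$ whenever $x_t\ne0$.

Let $R_{j,I}$ be the convolution of $R_I$ with $\mathcal N(0,\Omega_j)$, and write $R_j$ for the full sample. Explicitly,
\begin{equation}\label{Rj}
R_{j,I}(\delta)=\sum_{t\in I}z_t\bigg[\int\Phi\Big(\frac{x_t'\delta-u}{h_{tj}}\Big)F_t^*({\sf d}u)-\Phi\Big(\frac{x_t'\delta-u_t}{h_{tj}}\Big)\bigg].
\end{equation}
By construction, $R_{j,I}$ is the convolution of $R_{j+1,I}$ with $\mathcal N(0,\Gamma_j)$.

\begin{lemma}\label{smooth}
W.p.a.1, uniformly in $j\le\jb$, $I$, $\Vert\delta\Vert\le1$, and $\zeta\in\mathbb R^p$,
\begin{align}
|R_{j,I}(\delta+\zeta)-R_{j,I}(\delta)|&\la p+\omega_j\Vert\zeta\Vert/\eta_j,\label{first}\\
|R_{j}(\delta+\zeta)+R_{j}(\delta-\zeta)-2R_{j}(\delta)|&\la p+\omega_j\Vert\zeta\Vert^2/\eta_j^2.\label{second}
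\end{align}
\end{lemma}

\textbf{Proof of Lemma \ref{smooth}.} For fixed $\delta$ and $\zeta$, both expressions are sums of martingale differences bounded by $4K$. The first and second differences of $\Phi(\cdot/h)$ with step $b$ have squared $L^2(\mathbb R)$ norms at most $b^2h^{-1}\int\phi^2$ and $b^4h^{-3}\int(\phi')^2$, respectively. As $f_t\le K$, \eqref{mom} shows that the conditional variances sum to $\tO(n\Vert\zeta\Vert^2/\eta_j)$ and $\tO(n\Vert\zeta\Vert^4/\eta_j^3)$. Lemma \ref{free} with $r=p$ gives both bounds for $\delta,\zeta\in\mathcal D$. Rounding is harmless, because $R_{j,I}$ has Lipschitz constant $\tO(n^2)$. For $\Vert\zeta\Vert>n$, the bounds follow from $|R_{j,I}|\le nK$. \qed

The next lemma is the main step. Its second part allows us to condition on a vector that depends on future observations.

\begin{lemma}\label{gauss}
Fix $j<\jb$. On an extension of the probability space, there are random vectors $X$ and $\Xi$ with the following properties, where $W$ stands for either $X+\Xi$ or $X-\Xi$.
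\begin{enumerate}
\item[\textnormal{($i$)}] $W\sim\mathcal N(0,B_j)$, independently of $\F_{t_j}$.
\item[\textnormal{($ii$)}] For $t>t_j$, the distribution function of $u_t$ given $\F_{t-1}$, $\psi_t$, and $W$ is $F_t^*$.
\item[\textnormal{($iii$)}] On $\mathcal E$, outside an event of probability $n^{-2}$, we have $X=M_{I_j}(0)$ and $\Vert\Xi\Vert^2\la p\epsilon_jm_j$.
\end{enumerate}
\end{lemma}

\textbf{Proof of Lemma \ref{gauss}.} A standard Brownian motion leaves $(\tau-1,\tau)$ at a point that is distributed as $\psi_t$. The exit time has mean $\sigma^2$ and an exponential tail. Let $U_1,\dots,U_n$ be uniform variables and $\zeta_0\sim\mathcal N(0,I_p)$, independent of each other and of $\F_n$. Use $U_t$ to draw a stopped Brownian path $\mathcal B_t(\cdot)$ from its conditional law given that the exit point equals $\psi_t$. Denote its exit time by $T_t$. Put
\[
\G_t\coloneqq\sigma(\F_t,U_1,\dots,U_t),\qquad\G_t^-\coloneqq\sigma(\G_{t-1},\psi_t,U_t)\subset\G_t.
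\]
The pair $(\psi_t,U_t)$ is independent of $\G_{t-1}$. Hence $\mathcal B_t$ is a stopped Brownian motion that is independent of $\G_{t-1}$.

Start from $X_{t_j}\coloneqq0$ and $\Lambda_{t_j}\coloneqq B_j$. For $t\in I_j$, let $T_t^*$ be the largest $r\le T_t$ for which $\Lambda_{t-1}-rx_tx_t'$ is positive semidefinite, and set
\[
X_t\coloneqq X_{t-1}+x_t\mathcal B_t(T_t^*),\qquad\Lambda_t\coloneqq\Lambda_{t-1}-T_t^*x_tx_t'.
\]
Keep both constant after $t_{j+1}$. Finally, let $X\coloneqq X_n$ and $\Xi\coloneqq\Lambda_n^{1/2}\zeta_0$.

The time $T_t^*$ is the minimum of $T_t$ and a $\G_{t-1}$-measurable bound. Optional stopping of the exponential martingale of $\mathcal B_t$, which is bounded up to $T_t$, shows that $\exp(\theta'X_t+\theta'\Lambda_t\theta/2)$ is a $(\G_t)$-martingale for each $\theta\in\mathbb R^p$. Its terminal value is $\Ex[e^{\theta'W}\mid\G_n]$. Consequently,
\begin{equation}\label{cond}
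W\mid\G_t\ \sim\ \mathcal N(X_t,\Lambda_t),\qquad t\ge t_j.
\end{equation}
Taking $t=t_j$ proves ($i$).

For $t>t_j$, the law in \eqref{cond} is $\G_t^-$-measurable. Thus $W$ and $\G_t$ are conditionally independent given $\G_t^-$. The law of $u_t$ given $\G_t^-$ and $W$ is therefore its law given $\G_t^-$. This law is $F_t^*$, since the auxiliary uniforms are independent of $\F_n$. Iterated expectations give ($ii$).

For ($iii$), truncate $T_t$ at $\ell^2$. With probability at least $1-n^{-3}$ this changes no $T_t$, and it changes the mean by at most $n^{-3}$. For $v$ in a $1/4$-net of the unit sphere, apply Lemma \ref{free} to the centred truncated times with weights $(x_t'v)^21\{(x_t'v)^2\le2K\}$. The omitted dates contribute $\tO(p)$. Since $p\le d\le m_j$, we get
\[
\Big\Vert\sum_{t\in I_j}(T_t-\sigma^2)x_tx_t'\Big\Vert\la\sqrt{pm_j}\le m_j(d/m_j)^{1/4}.
\]
Combine this with Assumption \ref{C} for $m_j$ and $m_{j+1}$. If $C_0$ is large enough, then
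\[
\Big\Vert\sum_{t\in I_j}T_tx_tx_t'-\sigma^2\sum_{t\in I_j}J_t\Big\Vert\le\epsilon_jm_j.
\]
The eigenvalues of $B_j-\sum_{t\in I_j}T_tx_tx_t'$ thus lie in $[0,2\epsilon_jm_j]$. By induction, $T_t^*=T_t$ throughout $I_j$, so that $X=M_{I_j}(0)$ and $\Vert\Lambda_n\Vert\le2\epsilon_jm_j$. Lastly, $\Vert\zeta_0\Vert^2\la p$ with probability at least $1-n^{-3}$. \qed

\begin{lemma}\label{conc}
Let $Z\sim\mathcal N(0,\Gamma)$, let $\Psi$ be measurable with $|\Psi|\le n^2$, and let $\mathsf w$ be non-decreasing. Suppose that $|\Psi(\tilde\zeta)-\Psi(\zeta)|\le\mathsf w(\Vert\tilde\zeta-\zeta\Vert)$ for all $\tilde\zeta$ and all $\zeta$ in a set $\mathcal A$ with $\mathsf P(Z\in\mathcal A)\ge3/4$. Then, with probability at least $1-n^{-3}$,
\[
|\Psi(Z)-\Ex\Psi(Z)|\le2\,\mathsf w(\ell\Vert\Gamma\Vert^{1/2})+1.
\]
\end{lemma}

\textbf{Proof of Lemma \ref{conc}.} Let $\mu$ be a median of $\Psi(Z)$. The sets $\mathcal A\cap\{\Psi\le\mu\}$ and $\mathcal A\cap\{\Psi\ge\mu\}$ have probability at least $1/4$ each. By the Gaussian isoperimetric inequality (Borell, 1975), $Z$ lies within distance $\ell\Vert\Gamma\Vert^{1/2}$ of both, except with probability $2\Phi(1-\ell)\le n^{-3}$. In that case, $|\Psi(Z)-\mu|\le\mathsf w(\ell\Vert\Gamma\Vert^{1/2})$. Taking expectations gives $|\Ex\Psi(Z)-\mu|\le\mathsf w(\ell\Vert\Gamma\Vert^{1/2})+2/n$. \qed

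\textbf{Proof of Proposition \ref{main}.} We work on the intersection of $\mathcal E$ with the events in Lemmas \ref{basic} and \ref{smooth}. For each $j$, we discard further events of probability $O(n^{-2})$. This is harmless, as $\jb\le2\ell$.

{\it Step 1: Newton steps.} Define $c_0\coloneqq0$ and $c_{j+1}\coloneqq(nH)^{-1}M_{(0,t_{j+1}]}(c_j)$, so that $c_j$ is $\F_{t_j}$-measurable. Put $\Delta_j\coloneqq(nH)^{-1}M_{I_j}(0)$. We claim that, uniformly in $j$,
\begin{equation}\label{centres}
\Vert\hat\delta-c_j\Vert\la\eta_j,\qquad\Vert c_{j+1}-c_j-\Delta_j\Vert\la\omega_j/n.
\end{equation}
Let $r_j\coloneqq nH(\hat\delta-c_j)-M_{(t_j,n]}(0)$ and $\varrho_j\coloneqq\Vert\hat\delta-c_j\Vert/\eta_j$. Lemma \ref{basic} gives $\varrho_0\la1$, $\Vert r_0\Vert\la\omega_0$, and
\[
r_{j+1}=\big[M_{(0,t_{j+1}]}(\hat\delta)-M_{(0,t_{j+1}]}(c_j)\big]+\big[M_{(t_{j+1},n]}(\hat\delta)-M_{(t_{j+1},n]}(0)\big]+\tO(p).
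\]
Apply Lemma \ref{basic}($i$) to both brackets. Because $pm_{j+1}\sqrt{p/n}\le\omega_{j+1}^2$ and $m_j\le2m_{j+1}$, we obtain $\Vert r_{j+1}\Vert\la\omega_{j+1}(1+\sqrt{\varrho_j})$. Moreover, $\Vert M_{(t_{j+1},n]}(0)\Vert\la n\eta_{j+1}$ and $\omega_{j+1}\le n\eta_{j+1}$. There is hence one constant $C$ such that $\varrho_0\le\ell^C$ and $\varrho_{j+1}\le\ell^C(1+\sqrt{\varrho_j})$ for all $j$. By induction, $\varrho_j\le4\ell^{2C}$, and so $\Vert r_j\Vert\la\omega_j$. Since $r_j-r_{j+1}=nH(c_{j+1}-c_j-\Delta_j)$, \eqref{centres} follows. In particular, $c_j$ and $c_j+\Delta_j$ have norm at most $1/2$.

{\it Step 2: a Gaussian step.} Fix $j<\jb$, take $W$ from Lemma \ref{gauss}, and let $Z\coloneqq(nH)^{-1}W\sim\mathcal N(0,\Gamma_j)$. We show that
\begin{equation}\label{step}
|R_{j+1}(c_j+Z)-R_j(c_j)|\la p+\sqrt{n\eta_j}.
\end{equation}

Consider first the dates in $P\coloneqq(0,t_j]$. The function $\Psi(\zeta)\coloneqq R_{j+1,P}(c_j+\zeta)$ is $\F_{t_j}$-measurable, while $Z$ is independent of $\F_{t_j}$. The conditional mean of $\Psi(Z)$ is therefore $R_{j,P}(c_j)$. The event that $\Vert c_j\Vert\le1/2$ and that \eqref{first} holds for $R_{j+1,P}$ belongs to $\F_{t_j}$. On this event, apply Lemma \ref{conc} conditionally, with $\mathcal A=\{\Vert\zeta\Vert\le1/2\}$. As $\Vert\Gamma_j\Vert^{1/2}\la\eta_j/\sqrt p$, the dates in $P$ contribute
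\[
\tO(p+\omega_j/\sqrt p)=\tO(p+\sqrt{n\eta_j}).
\]

By \eqref{Rj}, a date $t>t_j$ contributes $z_t[\int\pi_t\,{\sf d}F_t^*-\pi_t(u_t)]$, where
\[
\pi_t(u)\coloneqq\Phi\Big(\frac{x_t'(c_j+Z)-u}{h_{t,j+1}}\Big)-\Phi\Big(\frac{x_t'c_j-u}{h_{tj}}\Big).
\]
The $\sigma$-fields $\mathcal H_{t-1}\coloneqq\sigma(\F_{t-1},\psi_t,W)$ increase with $t$, and the function $\pi_t$ is $\mathcal H_{t-1}$-measurable. By Lemma \ref{gauss}($ii$), the contributions are martingale differences for this filtration. They are bounded by $2K$, and their conditional variances are
\[
\la\int|\pi_t(u)|\,{\sf d}u\le|x_t'Z|+h_{t,j+1}+h_{tj}.
\]
We have $\Vert Z\Vert\la\eta_j$ outside an event of probability $n^{-3}$. By \eqref{mom}, the variances then sum to $\tO(n\eta_j)$. Lemma \ref{free} with $r=1$ completes the proof of \eqref{step}.

{\it Step 3: the actual step.} By Lemma \ref{gauss}($iii$), the two choices of $Z$ are $\Delta_j\pm\zeta$, where $\zeta\coloneqq(nH)^{-1}\Xi$ satisfies $\Vert\zeta\Vert^2\la\epsilon_j\eta_j^2$. Average \eqref{step} over both choices and use \eqref{second} to get
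\[
|R_{j+1}(c_j+\Delta_j)-R_j(c_j)|\la p+\sqrt{n\eta_j}+\omega_j\epsilon_j.
\]
By \eqref{first} and \eqref{centres}, replacing $c_j+\Delta_j$ by $c_{j+1}$ costs $\tO(p+\omega_j^2/(n\eta_j))=\tO(p)$. Now $\omega_j\epsilon_j\la p^{3/4}d^{1/4}$, $p\le p^{3/4}d^{1/4}$, and $n\eta_j\le\sqrt{np}$. Hence
\begin{equation}\label{tele}
|R_{j+1}(c_{j+1})-R_j(c_j)|\la(np)^{1/4}+p^{3/4}d^{1/4}.
\end{equation}

{\it Step 4: the two ends.} The indicator $1\{u_t\le0\}$ is a function of $\psi_t$. In the formula \eqref{Rj} for $R_0(0)$, we may thus replace $\Phi(-u/h_{t0})$ by $\Phi(-u/h_{t0})-1\{u\le0\}$. The conditional variances of the summands are then seen to be $\tO(\eta_0)$, and Lemma \ref{free} with $r=1$ gives $|R_0(c_0)|\la(np)^{1/4}$.

At the other end, integrate Lemma \ref{basic}($ii$) with $\delta=\hat\delta$ over $\tilde\delta\sim\mathcal N(c_{\jb},\Omega_{\jb})$. By \eqref{centres} and $m_{\jb}\le2d$,
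\[
|R(\hat\delta)-R_{\jb}(c_{\jb})|\la p+\sqrt{np\eta_{\jb}}\la p^{3/4}d^{1/4}.
\]
Summing \eqref{tele} over $j<\jb$ yields $|R(\hat\delta)|\la(np)^{1/4}+p^{3/4}d^{1/4}$. Insert this in Lemma \ref{basic}($iv$) and divide by $\sqrt n$. \qed

\textbf{Proof of Corollary \ref{clt}.} We have $a'Va\ge\sigma^2K^{-3}$. The martingale differences $z_t\psi_t/\sqrt{na'Va}$ are uniformly $\tO(n^{-1/2})$. By Assumption \ref{C} with $m=n$, their conditional variances sum to $1+\tO((d/n)^{1/4})$ w.p.a.1. The claim follows from the martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1, with a constant limiting variance), Proposition \ref{main}, and \eqref{growth}. \qed

\textbf{Proof of Corollary \ref{wald}.} Repeat the proof of Lemma \ref{basic}($i$) with weights $(x_t'v)^2$, a $1/4$-net for $v$, and thresholds $x_t'\delta\pm b_n$. Uniformly in $\Vert\delta\Vert\le1$, the matrix $\sum_t1\{|u_t-x_t'\delta|\le b_n\}x_tx_t'$ differs from the sum of its conditional means by $\tO(p+\sqrt{pnb_n})$. By Assumptions \ref{A} and B.2 and by \eqref{mom}, the latter sum equals $2nb_n\{H+\tO(b_n+\Vert\delta\Vert+\sqrt{p/n})\}$. As $p\le\sqrt n$, it follows that $\Vert\hat H-H\Vert\le n^{-c'}$ w.p.a.1 for some $c'>0$. Consequently, $\Vert\hat V-V\Vert\la n^{-c'}+(d/n)^{1/4}$, which is $o(K^{-3})$ under \eqref{growth}. Every unit vector in the column space of $D$ satisfies B.3 with $\kappa+1$ in place of $\kappa$. Corollary \ref{clt} and the Cram\'er--Wold device give $\sqrt n(D'VD)^{-1/2}D'\hat\delta\to_d\mathcal N(0,I_{p_0})$, and the claim follows. \qed

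\textbf{Proof of Proposition \ref{lower}.} Let $\F_t$ be generated by the first $t$ observations and $x_{t+1}$. All bounds below hold w.p.a.1. Write $b\ll b'$ if $b\le n^{-c}b'$ for some fixed $c>0$. Put $N\coloneqq\sqrt{pd}$, so that $\omega^2=pN$ and $nh$ is of order $N$. From \eqref{range},
\begin{equation}\label{orders}
p\ll\sqrt n\ll\omega\ll N\ll p^2,\qquad d\ll n.
\end{equation}

{\it Step 1: the assumptions.} Assumptions \ref{A} and B.3 are immediate. The vectors $\tilde x_t\coloneqq(s_t,\xi_t')'$ are independent, isotropic, and sub-Gaussian, and $\min_t\Vert\tilde x_t\Vert^2\ge p/2$. For a fixed set $A$, Theorem 4.6.1 of Vershynin (2018) gives
\[
\Big\Vert\sum_{t\in A}(\tilde x_t\tilde x_t'-I_p)\Big\Vert\le C\big(\sqrt{|A|(p+y)}+p+y\big)
\]
with probability at least $1-2e^{-y}$. Use this for all non-empty $A$ with $y=3|A|\ell$. Use it with $y=4\ell$ for all intervals and for their even and odd parts. Now $x_t$ is the image of $\tilde x_t$ under one of at most three matrices, each with singular values in $[1/2,3/2]$. This proves B.1 and
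\begin{equation}\label{gram}
\Big\Vert\sum_{t\in I}(x_tx_t'-I_p)\Big\Vert\la p+\sqrt{p|I|}+\min(|I|,d)\qquad\text{for all }I.
\end{equation}
Assumption \ref{C} follows. So does B.2 if $\gamma\le(1+\alpha)/2$, because then $f_t(0)=f$ and $d\la\sqrt{np}$. Otherwise, $f_t(0)=f/\lambda_t^2$ for $t>n-d$. The sums of $f_t(0)x_tx_t'$ over the even and odd dates after $n-d$ are then within $\tO(\sqrt{pd})$ of $(fd/2)\operatorname{diag}(1,I_k\pm S/2)$. These two matrices add up to $fdI_p$, which again gives B.2.

{\it Step 2: the effect of the last observations.} Let $P\coloneqq(0,n-d]$ and $P^c\coloneqq(n-d,n]$. Define
\[
c\coloneqq(0,\tilde b')',\qquad Z\coloneqq\frac1{nf}\sum_{t\in P^c}(0,w_t')'\psi_t.
\]
Here $\psi_t=\pm1/2$ is independent of $\xi_t$. In both versions of Algorithm 1, the covariance matrices of $w_t$, $t\in P^c$, average to $I_k+S/4$. Given the first $n-d$ observations, the last $k$ coordinates of $Z$ are therefore exactly
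\[
\mathcal N\big(0,(h^2/k)(I_k+S/4)\big).
\]
In particular, $n\Vert Z\Vert\la N$.

Proposition \ref{main} and \eqref{orders} give $n|\hat\delta_1|\la\omega$. For the other coordinates, apply Lemma \ref{basic}($iii$) to the full regression and to the regression defining $\tilde b$. Subtracting the two expansions shows that the last $k$ coordinates of $nf(\hat\delta-c-Z)$ agree with those of
\[
\big[M_P(\hat\delta)-M_P(c)\big]+\big[M_{P^c}(\hat\delta)-M_{P^c}(0)\big]-dfc+\tO(p).
\]
By Lemma \ref{basic}($i$), the second bracket is $\tO(p+\omega(d/n)^{1/4})\ll\omega$. Also, $d\Vert c\Vert\la N\sqrt{d/n}$. Hence
\[
n\Vert\hat\delta-c-Z\Vert\la\omega+\big(np\Vert\hat\delta-c\Vert\big)^{1/2}+N\sqrt{d/n}.
\]
This implies first $n\Vert\hat\delta-c\Vert\la N$, and then $n\Vert\hat\delta-c-Z\Vert\ll N$.

Now take the first coordinate in Lemma \ref{basic}($iii$). We have $|a'M_{P^c}(0)|\la\sqrt d\ll\omega$, so that $|a'M_{P^c}(\hat\delta)|\ll\omega$. By Lemma \ref{basic}($i$), $\Vert M_P(\hat\delta)-M_P(c+Z)\Vert\ll\sqrt{pN}=\omega$. Thus
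\[
|nf\hat\delta_1-a'M_P(c+Z)|\ll\omega.
\]
Let $\mu$ be the mean of $a'M_P(c+Z)$ given the first $n-d$ observations. Apply Lemma \ref{conc} conditionally, with the modulus from Lemma \ref{basic}($i$). It gives $|a'M_P(c+Z)-\mu|\la p+p^{1/2}d^{1/4}\ll\omega$. It remains to show that $\mu\ga\omega$.

{\it Step 3: the conditional mean.} For $t\in P$ we have $\Vert w_t\Vert^2=k$. The conditional variance of $x_t'Z$ is hence $h^2(1+\chi_t)$, where $\chi_t\coloneqq w_t'Sw_t/(4k)\in[-1/4,1/4]$. Therefore,
\[
\mu=\sum_{t\in P}s_t\bigg[\Phi\bigg(\frac{w_t'\tilde b}{\sqrt{1+h^2(1+\chi_t)}}\bigg)-\Phi\bigg(\frac{v_t}{\sqrt{1+\chi_t}}\bigg)\bigg].
\]
The first term in the bracket is $\Phi(w_t'\tilde b)+O(h^2)$, and $nh^2=O(p)$. By Taylor's formula, the second is $\Phi(v_t)-g_t\chi_t/2+O(\chi_t^2e^{-v_t^2/4})$. The signs $(s_t)_{t\in P}$ are independent of $(w_t,y_t)_{t\in P}$, and thus of $\tilde b$, $v_t$, and $g_t$. Hoeffding's inequality gives $\sum_Ps_t[\Phi(w_t'\tilde b)-\Phi(v_t)]=\tO(\sqrt n)$. Consequently,
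\begin{equation}\label{mu}
\mu=\frac{\operatorname{tr}(QS)}{8k}+O\Big(\sum_{t\in P}\chi_t^2e^{-v_t^2/4}\Big)+\tO(\sqrt n).
\end{equation}

{\it Step 4: the size of the terms in \eqref{mu}.} For a fixed vector $b$, count the dates $t\in P$ at which $w_t'b-u_t$ lies in $[h,2h]$, or in $[-\ell h,\ell h]$. By Lemma \ref{free} and \eqref{ties}, each count differs from the sum of the conditional probabilities by $\tO(p+\sqrt{pN})\ll N$, uniformly in $\Vert b\Vert\le1$. Since $\sum_P(w_t'\tilde b)^2\la p$, at least half of the dates in $P$ satisfy $|w_t'\tilde b|\le1$. Taking $b=\tilde b$, we find that $\ga N$ dates have $v_t\in[1,2]$, while $\la N$ dates have $|v_t|\le\ell$. Together with $g_t^2\le e^{-v_t^2/4}$ and B.1, this yields
\begin{equation}\label{counts}
N\la\sum_{t\in P}g_t^2\le\sum_{t\in P}e^{-v_t^2/4}\la N,\qquad\Big\Vert\sum_{t\in P}g_t^2w_tw_t'\Big\Vert\la N.
\end{equation}
Moreover, $|w_t'w_{t'}|\la\sqrt p$ for all distinct $t,t'\in P$, by Hoeffding's inequality.

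Condition on $(w_t,y_t)_{t\in P}$, so that only the signs in $Q$ are random. For symmetric $k\times k$ matrices $A_t$, Theorem 1.2 of Tropp (2012) gives $\mathsf P(\Vert\sum s_tA_t\Vert\ge y)\le2k\exp\{-y^2/(2\Vert\sum A_t^2\Vert)\}$. By \eqref{counts}, $\Vert Q\Vert\la\sqrt{kN}\le\omega$. Next, $\Vert Q\Vert_F^2$ has mean $k^2\sum g_t^2$ and variance
\[
2\sum_{t\ne t'}g_t^2g_{t'}^2(w_t'w_{t'})^4\la p^2\Big(\sum g_t^2\Big)^2.
\]
Chebyshev's inequality gives $\Vert Q\Vert_F^2\ga p^2N$. Hence
\[
\frac{\operatorname{tr}(QS)}{8k}=\frac{\Vert Q\Vert_F^2}{8k\max\{\Vert Q\Vert,\omega\}}\ga\frac{pN}\omega=\omega.
\]
Finally, Hoeffding's inequality shows that, uniformly in $t\in P$,
\[
|w_t'Qw_t|=\Big|s_tg_tk^2+\sum_{t'\ne t}s_{t'}g_{t'}(w_t'w_{t'})^2\Big|\la p^2+p\sqrt N\la p^2.
\]
Thus $|\chi_t|\la p/\omega$, and the second term in \eqref{mu} is $\tO(Np^2/\omega^2)=\tO(p)$. By \eqref{orders}, $\mu\ga\omega$. It follows that $\sqrt n\,\hat\delta_1\ga\omega/\sqrt n=(p^3d/n^2)^{1/4}$.

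The bound on $\hat V-V$ in the proof of Corollary \ref{wald} does not use \eqref{growth}, and it tends to zero here because $d\ll n$. As $V=I_p/(4f^2)$, the $t$-statistic diverges. \qed

\textbf{Proof of Corollary \ref{threeseven}.} Condition \eqref{lln} implies Assumption \ref{C} with $J_t=J$ and $d=\sqrt{np}$. Then $p^3d/n^2\le n^{(7\alpha-3)/2}$, and ($i$) follows from Corollary \ref{wald}. If $\alpha>3/7$, then $\gamma=(1+\alpha)/2$ satisfies \eqref{range}. Algorithm 1 has IID normal errors in this case, and \eqref{gram} implies \eqref{lln}. Proposition \ref{lower} gives the first claim in ($ii$). Since $\Ex\Vert\sum_tx_tu_t\Vert^2=O(np)$, \eqref{lln} also gives, w.p.a.1,
\[
\sqrt n\,a'(\hat\beta_{\rm LS}-\beta)=n^{-1/2}\sum_{t=1}^ns_te_t+\tO(p/\sqrt n).
\]
The first term is standard normal, and the second vanishes. \qed

\textbf{Proof of Proposition \ref{ar}.} Here $c$ and $C$ denote positive constants that may change from line to line, and $Y_t$ is centred.

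{\it Step 1: concentration.} Start the recursion from fixed values. By D.1 and Young's inequality, the resulting path is a Lipschitz function of the innovations, with constant $L/(1-\rho)$ for the Euclidean norms. If two paths share their innovations, their largest distance over $q$ consecutive dates shrinks by the factor $\rho$ every $q$ periods. Moving the starting date to $-\infty$ therefore recovers the stationary process. By Gaussian concentration, every $1$-Lipschitz function $\Psi$ of finitely many $Y_t$ satisfies
\begin{equation}\label{lip}
\mathsf P(|\Psi-\Ex\Psi|\ge y)\le2e^{-cy^2}.
\end{equation}
Set $J_t\coloneqq\Ex x_tx_t'$ and $H\coloneqq\Ex\varphi(x_t)x_tx_t'$. Their eigenvalues lie in $[c,C]$, by \eqref{lip}, D.2, and D.3. Applying \eqref{lip} to $z_t$ proves B.3. Applying it to $\Vert x_t\Vert$ gives $\min_t\Vert x_t\Vert\ge c\sqrt p-\ell$ w.p.a.1. As $\Vert x_t\Vert\ge1$, the first part of B.1 follows.

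{\it Step 2: the second part of B.1.} We show that it holds with probability at least $1-e^{-c\ell^2}$. If $q<\ell^5$, it follows from $\max_t\Vert x_t\Vert^2\la1$. Otherwise, let $s\coloneqq\lfloor q/\ell^5\rfloor$. For one component series $(Y_{t,l})_t$, consider
\[
\Psi\coloneqq\sup\Big\{\sum_{t=1}^n\sum_{i=1}^qb_tv_iY_{t-i,l}:\ \Vert b\Vert=\Vert v\Vert=1,\ b\text{ has at most }s\text{ non-zero entries}\Big\}.
\]
By Young's inequality, $\Psi$ is a $\sqrt q$-Lipschitz function of the series.

Suppose first that the series is IID standard normal. Then $(Y_{t-i,l})_{i,t}$ consists of $n$ columns of a partial random circulant matrix with $q$ rows and $n+q$ columns. By Theorem 4.1 of Krahmer et al.\ (2014), this matrix, divided by $\sqrt q$, has restricted isometry constant of order $s$ at most $1/2$ with probability at least $1/2$, provided that $q\ge Cs\ell^4$. Hence the median of $\Psi$ is at most $\sqrt{2q}$, and $\Ex\Psi\le C\sqrt q$.

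The actual series is a sub-Gaussian vector by \eqref{lip}. Talagrand's comparison inequality (Vershynin, 2018, Corollary 8.6.3) bounds the expected supremum of linear forms in such a vector by a constant times its Gaussian counterpart. Thus $\Ex\Psi\le C\sqrt q$ in general, and \eqref{lip} gives $\Psi\le\ell\sqrt q$ with the required probability. Summing over the components and the intercept, we get $\Vert\sum_{t\in A}x_tx_t'\Vert\la q$ whenever $|A|\le s$. A general set $A$ splits into $\lceil|A|/s\rceil$ such sets, which proves B.1.

{\it Step 3: Assumptions B.2 and \ref{C}.} Let $\varphi_0$ be either $\varphi$ or the constant one. Fix $m\in[p,n]$, and split the last $m$ dates into consecutive blocks of length $\bar q\coloneqq q\lceil\ell^2\rceil$, the last block possibly being shorter. Let $A_i$ be the sum of $\varphi_0(x_t)x_tx_t'$ over block $i$. If this block starts at date $t_0+1$, define $A_i^\circ$ in the same way after replacing all $\eps_t$ with $t\le t_0-\bar q$ by fresh independent copies.

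Each $A_i^\circ$ has the law of $A_i$. The $A_i^\circ$ with even $i$ are independent, as are those with odd $i$. By the contraction in Step 1, the effect of the replacement on the regressors in the block is damped by a factor $\rho^{\ell^2-2}$. With \eqref{lip} and D.3, this gives $\sum_i\Vert A_i-A_i^\circ\Vert\le1$ with probability at least $1-n^{-3}$.

By Step 2, $\Vert A_i^\circ\Vert\le\ell^Cp$ with probability at least $1-e^{-c\ell^2}$, and $\Ex\Vert A_i^\circ\Vert^2\le n^C$. Truncating the $A_i^\circ$ at this level therefore changes the sum of their means by $o(1)$. The matrix Bernstein inequality (Tropp, 2012, Theorem 1.4) bounds a sum of $r$ independent centred symmetric $p\times p$ matrices of norm at most $b$ by $Cb(\sqrt{r\ell}+\ell)$, with probability at least $1-n^{-3}$. Applying it to the even and odd blocks gives, with probability $1-O(n^{-3})$,
\[
\bigg\Vert\sum_{t=n-m+1}^n\big(\varphi_0(x_t)x_tx_t'-\Ex\varphi_0(x_t)x_tx_t'\big)\bigg\Vert\la p\sqrt{m/\bar q+1}\la\sqrt{pm}.
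\]
A union bound over $m$ proves B.2 and Assumption \ref{C} with $d=p$. The remaining claims follow from Proposition \ref{main} and Corollary \ref{wald}. \qed

\end{document}
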